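\documentclass[12pt]{amsart}
\usepackage[a4paper,hmargin=2cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Num}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\smin}{s_{\min}}
\newcommand{\qm}{q_{\max}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Equilibria of random neural networks]{Complexity of equilibria of random neural networks and the transition to chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

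\begin{abstract}
We count the equilibria of the random recurrent neural network of Sompolinsky, Crisanti and Sommers. With high probability there is exactly one if the gain $g$ is below $1$, and there are exponentially many for every $g>1$. This proves, for typical networks, the explosion of equilibria that Wainrib and Touboul predicted from a heuristic first moment computation. For $g$ slightly above $1$ we determine the exponential growth rate exactly. It vanishes like $\frac{16}{81}(g-1)^3$, and not quadratically as they predicted.

Following the approach of Belius and Schmidt to spherical spin glasses, we show analytically that the Kac--Rice two point function is largest at overlap zero. A noise stability argument then gives a lower bound that holds with high probability.
\end{abstract}

\maketitle

\section{Introduction}
The random recurrent neural network
\begin{equation}\label{eq: ode}
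\dot x=-x+\frac{g}{\sqrt N}\,G\phi(x),\qquad x\in\R^N,
\end{equation}
is a standard model of high-dimensional chaos and a basic model of theoretical neuroscience \cite{SCS88}. Here $G$ is an $N\times N$ matrix of independent standard Gaussians, $g>0$ is the gain, and the sigmoid $\phi$, usually $\tanh$, acts on each coordinate. According to \cite{SCS88} the dynamics becomes chaotic at $g=1$. Wainrib and Touboul \cite{WT13} proposed that the mechanism is an explosion of the number of equilibria. They argued that its mean grows like $e^{N(g-1)^2}$ just above the transition, with the same critical exponent as the largest Lyapunov exponent. We prove that the explosion happens exactly at $g=1$ \emph{for typical realizations of $G$}, and that the critical exponent is \emph{three}.

Throughout, $\phi$ is smooth, odd, concave on $[0,\infty)$, and bounded together with each of its derivatives. We assume $\phi'(0)=1$, $\phi'''(0)<0$ and $\phi'(x)\ge e^{-C(1+x^2)}$ for some $C$. Replacing $\phi(x)$ by $\phi(\lambda x)/\lambda$ does not change the number of equilibria, so we normalize $\phi'''(0)=-2$, as for $\tanh$. The \emph{activity} of $x\in\R^N$ is $q(x)=\frac1N\sum_i\phi(x_i)^2$. It is less than $\qm:=\sup\phi^2$. We study
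$$\Num(D)=\text{Number of equilibria $x$ of \eqref{eq: ode} with } q(x)\in D,\qquad \Num=\Num([0,\qm]).$$

\begin{theorem}[Sharp transition]\label{thm: transition}
If $g<1$ then $\P(\Num=1)\to1$ as $N\to\infty$. If $g=1$ then $\frac1N\ln\Num\to0$ in probability. If $g>1$ then there is $c>0$ such that $\P(\Num\ge e^{cN})\to1$.
\end{theorem}

To describe the growth rate let $Z$ be a standard Gaussian. For $q\in(0,\qm]$, $t\in[0,1]$ and $\tau\in\R$ put
\begin{equation}\label{eq: Psi}
\begin{gathered}
u(y)=\frac{\phi(g\sqrt q\,y)}{\sqrt q},\qquad \ell(y)=\sqrt{1+t\,u'(y)^2},\\
\Psi(q,t,\tau)=\ln\E\Big[\ell(Z)e^{-\frac\tau2u(Z)^2}\Big]+\frac{\tau-t}2,
\end{gathered}
\end{equation}
and
$$I(q,t)=\inf_{\tau\in\R}\Psi(q,t,\tau),\qquad I(q)=\max_{t\in[0,1]}I(q,t),\qquad \Sigma(g)=\sup_{q}I(q).$$
These are the rates produced by the first moment (see Lemma \ref{lem: first mom}). Our second result says that they are typical. In spin glass terminology, the quenched and annealed complexities agree.

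\begin{theorem}[Quenched complexity]\label{thm: quenched}
\leavevmode

a) For every $g>1$ there is $q_0>0$ such that for all $q\in(0,q_0)$ we have $I(q)>0$ and, for all $\eta>0$,
$$\lim_{\delta\searrow0}\limsup_{N\to\infty}\P\Big(\Big|\frac1N\ln\Num([q-\delta,q+\delta])-I(q)\Big|>\eta\Big)=0.$$

b) There is $g_0>1$ such that $\frac1N\ln\Num\to\Sigma(g)$ in probability for all $g\in(1,g_0)$. Moreover
\begin{equation}\label{eq: cubic}
\Sigma(g)=\frac{16}{81}(g-1)^3+O\big((g-1)^4\big)\qquad\text{as }g\searrow1.
\end{equation}
\end{theorem}

The constant in \eqref{eq: cubic} does not depend on $\phi$. The quadratic law of \cite{WT13} is the growth rate $\ln g-\frac12(1-g^{-2})$ of the Jacobian determinant near the origin. In the Kac--Rice formula this is cancelled by the Gaussian density (see \eqref{eq: linear limit}), and what remains comes from the curvature of $\phi$.

For larger gains we do not determine the rate of the total number. We only show that it lies between a positive constant and $\Sigma(g)$. We expect the upper bound to be sharp.

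\begin{conjecture}\label{conj}
For $\phi=\tanh$ the convergence in Theorem \ref{thm: quenched} b) holds for all $g>1$.
\end{conjecture}

Theorem \ref{thm: lower} gives a sufficient condition, whose main part is a bound on an explicit two-dimensional integral.

Our approach comes from Belius and Schmidt \cite{BS22}. They counted local maxima of spherical mixed $p$-spin models, prescribing only the radial derivative, which governs the Hessian, and leaving the energy free. They then showed by an analytic argument that the two point complexity is maximized at overlap zero. Likewise we prescribe only the parameters $q$ and $t$, which govern the Gaussian density and the Jacobian, and give the coordinates of an equilibrium the law that maximizes the first moment. The inequality of \cite{BS22} relies on isotropy and is not available here. Its role is played by Theorem \ref{thm: two point}, which we prove by writing the graph of $\phi$ in polar coordinates.

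A second difficulty is that the Jacobians have no spectral gap at zero. An equilibrium need not survive a perturbation of $G$, so Gaussian concentration does not apply to the count. We instead weight the equilibria so that the second moment can be computed up to a factor $1+o(1)$. This shows that the weighted count is close to a smoothed version of itself. To the latter we adapt a convexity argument of Talagrand \cite[Section 2.2]{Tal03}.

Mean numbers of equilibria of non-gradient systems given by isotropic Gaussian fields were computed in \cite{FK16,BFK21}, and \cite{FPRU25} treats such models with the replica method. Concentration is known for certain isotropic polynomial systems on the sphere \cite{Kiv24,Sub23}, by second moment arguments that go back to \cite{Sub17}. For first moments of gradient systems without rotation invariance see \cite{BBM22,CLS26}, and for a survey see \cite{RF23}. The closest works on the network \eqref{eq: ode} are \cite{WT13} and \cite{SKK25}, where the mean is evaluated for general $g$ with methods of theoretical physics. We know of no earlier proof that a typical network has exponentially many equilibria, at any gain.

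The paper is organized as follows. Section \ref{sec: moments} contains the moment computations. In Section \ref{sec: two point} we bound the two point function. In Section \ref{sec: whp} we pass from matching moments to a lower bound with high probability. Section \ref{sec: main} contains the proofs of Theorems \ref{thm: transition} and \ref{thm: quenched}.

\section{Formulas for the first and second moment}\label{sec: moments}
We state three lemmata and prove them afterwards. We write $|\cdot|$ for the Euclidean or Frobenius norm, $\langle x,y\rangle=\frac1N\sum_ix_iy_i$ and $\|x\|^2=\langle x,x\rangle$. Singular values $s_1\ge s_2\ge\dots$ are in decreasing order, and $\smin$ is the smallest. The centered Gaussian density with variance $s$ is $\gamma_s$, and that with $2\times2$ covariance $Q$ is $\gamma_Q$. A density evaluated at vectors means the product over the coordinates. ``With high probability'' means with probability tending to one. The constants $c,C>0$ do not depend on $N$.

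\begin{lemma}[First moment]\label{lem: first mom}
\leavevmode

a) For compact $D\subset(0,\qm]$ we have $\limsup_N\frac1N\ln\E[\Num(D)]\le\sup_DI$.

b) We have $\limsup_N\frac1N\ln\E[\Num([N^{-6},\qm])]\le\max\{\Sigma(g),0\}$. If $g<1$ the left hand side is negative.

c) With high probability $\Num([0,N^{-6}])=1$.
\end{lemma}

For the second moment fix $q\in(0,\qm)$ and $t\in[0,1]$. The function $\Psi(q,t,\cdot)$ is strictly convex. It tends to $\infty$ at $\pm\infty$, because $u^2$ takes values on both sides of $1$. Let $\tau=\tau(q,t)$ be its minimizer, and define the probability density
\begin{equation}\label{eq: nu}
\nu(y)=\mathcal Z^{-1}\ell(y)e^{-\frac\tau2u(y)^2}\gamma_1(y),\qquad \ln\mathcal Z=I(q,t)+\frac{t-\tau}2 .
\end{equation}
By minimality $\int u^2\nu=1$. For a positive definite $2\times2$ matrix $Q$ the \emph{two point function} is $F(Q)=\iint f_Q(y,\tilde y)\,dy\,d\tilde y$, where
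\begin{equation}\label{eq: fQ}
f_Q(y,\tilde y)=\frac{\ell(y)\ell(\tilde y)}{\mathcal Z^2}\,\gamma_Q(y,\tilde y)\exp\Big(-\frac\tau2\big(u(y),u(\tilde y)\big)Q^{-1}\big(u(y),u(\tilde y)\big)^T\Big).
\end{equation}
It equals $1$ at the identity matrix. We call $(q,t)$ \emph{admissible} if $\tau>0$, $I(q,t)>0$, and for every $\alpha_0>0$ there is $\delta_0>0$ such that
\begin{equation}\label{eq: two point cond}
F(Q)\le1-\delta_0\quad\text{whenever}\quad |Q_{11}-1|,|Q_{22}-1|\le\delta_0\ \text{ and }\ |Q_{12}|\ge\alpha_0 .
\end{equation}

Let $(q,t)$ be admissible and substitute $x=g\sqrt q\,y$. Then $y\neq0$ is an equilibrium if and only if $y=Gu(y)/\sqrt N$, that is
$$Ge_y=z_y,\qquad\text{where}\quad e_y=\frac{u(y)}{|u(y)|},\quad z_y=\frac y{\|u(y)\|}.$$
Up to sign the Jacobian at $y$ is $M_y=\mathrm{Id}-G\diag(u'(y_i))/\sqrt N$.

Let $\T$ be the set of $y\in\R^N$ with the following properties. The empirical means of $y_i^2$, $u(y_i)^2$ and $\ln\ell(y_i)$ are within $N^{-1/3}$ of their means under $\nu$, we have $\max_iy_i^2\le3\ln N$, and $|y_i|\in[1,2]$ for some $i$. Since $\nu\le C\gamma_1$, we have $\nu^{\otimes N}(\T)\to1$. By the lower bound on $\phi'$ there is $K_0\ge1$ with $u'(y_i)\ge N^{-K_0}$ on $\T$. Put $K=2K_0+3$, fix $\delta\in(0,I(q,t)/2)$, and define the set of matrices
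$$\Good_y=\Big\{G:\ \|G\|_\op\le N,\ \ \smin(M_y)\ge N^{-K},\ \ |\det M_y|\ge e^{-N(t/2+\delta)}\prod_i\ell(y_i)\Big\}.$$

\begin{lemma}[Typical determinant]\label{lem: det}
Fix $C_0\ge1$. Let $y\in\T$ and let $e_1=e_y,e_2,\dots,e_N$ be an orthonormal basis. Let $G^*$ be a random matrix with $G^*e_1=z_y$, such that $G^*e_2,\dots,G^*e_N$ are independent Gaussian vectors. Assume that they are standard, except that $G^*e_2$ may have a mean of norm at most $C_0\sqrt N$ and covariance $s^2\mathrm{Id}$ with $s\in[1/C_0,1]$. Then $\P(G^*\in\Good_y)\to1$, uniformly in all these choices.
\end{lemma}

The weighted count is
\begin{equation}\label{eq: L}
L=\sum_{y\in\T\text{ equilibrium}}w_y,\qquad w_y=\frac{\nu(y)\,\one\{G\in\Good_y\}}{\gamma_{\|u(y)\|^2}(y)\,|\det M_y|},
\end{equation}
with $w_y=0$ if $G\notin\Good_y$. Up to the truncations, $L$ is the likelihood ratio of the planted model, in which one samples $y$ from $\nu^{\otimes N}$ and conditions $G$ on $y$ being an equilibrium. Uniformly on $\T$,
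\begin{equation}\label{eq: weight}
\frac{\nu(y)}{\gamma_{\|u(y)\|^2}(y)}=\mathcal Z^{-N}e^{-N\tau/2+o(N)}\prod_i\ell(y_i),\qquad\text{so that}\qquad w_y\le e^{-N(I(q,t)-2\delta)}
\end{equation}
for large $N$.

Let $v=\int y^2\nu$ and $m=\int yu\,\nu$. We have $v<1$, since $\nu/\gamma_1$ is strictly decreasing in $|y|$. We have $m^2<v$ by Cauchy--Schwarz, since $u$ is not linear. Therefore
$$\Gamma(\lambda)=\big((1-\lambda m^2)^2-\lambda^2(1-v)^2\big)^{-1/2}$$
is finite and smooth on $[0,1]$.

\begin{lemma}[Second moment]\label{lem: sec mom}
If $(q,t)$ is admissible then
$$\E[L]\to1,\qquad\limsup_{N\to\infty}\E[L^2]\le\Gamma(1),\qquad \E\Big|\sum_yw_y\,e_ye_y^T\Big|^2\to0.$$
\end{lemma}

The proofs use four standard facts. In the original variable write $M(x)=\mathrm{Id}-\frac g{\sqrt N}G\diag(\phi'(x_i))$. The Kac--Rice formula \cite[Theorems 6.3 and 6.4, Proposition 6.5]{AW09} gives, for measurable $\psi\ge0$,
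\begin{equation}\label{eq: KR}
\E\sum_{x\ne0\text{ equilibrium}}\psi(x,G)=\int\gamma_{g^2q(x)}(x)\,\E\big[|\det M(x)|\,\psi(x,G)\ \big|\ x\text{ is an equilibrium}\big]\,dx.
\end{equation}
Its analogue, with the joint density and the product of two determinants, holds for pairs $x,\tilde x$ with $\phi(x),\phi(\tilde x)$ linearly independent.

Second, let $Y$ be a square matrix of size at most $N$ with independent Gaussian entries of arbitrary means and variances at least $s^2/N$. By \cite[Theorem 3.3]{SST06}, after conditioning on the excess variance,
\begin{equation}\label{eq: SST}
\P(\smin(Y)\le\eta)\le3N\eta/s .
\end{equation}

Third, Taylor's formula shows that distinct equilibria $x,\tilde x$ satisfy
\begin{equation}\label{eq: isolation}
|x-\tilde x|\ge c\sqrt N\,\smin(M(x))/\|G\|_\op .
\end{equation}

Finally, if $A$ is deterministic and $Y$ has independent centered Gaussian rows of covariance $\Xi/N$, then
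\begin{equation}\label{eq: det squared}
\E[\det(A+Y)^2]=\int_0^\infty Ne^{-Ns}\det(A^TA+s\,\Xi)\,ds .
\end{equation}
To see this, assume by continuity that $A$ is invertible. Multiplying by $A^{-1}$ on the right and conjugating by an orthogonal matrix reduces to $A=\mathrm{Id}$ and diagonal $\Xi$. Then $\det(\mathrm{Id}+Y)$ is the sum of the principal minors $\det Y_S$. They are orthogonal in $L^2$ and have second moments $|S|!\,N^{-|S|}\prod_{i\in S}\Xi_{ii}$. Since $k!N^{-k}=\int_0^\infty Ne^{-Ns}s^kds$, this gives \eqref{eq: det squared}.

\begin{proof}[\bf Proof of Lemma \ref{lem: first mom}]
Let $e=\phi(x)/|\phi(x)|$ and $\Delta=\diag(\phi'(x_i))$. Given that $x$ is an equilibrium, $M(x)$ has the form $A+Y$ of \eqref{eq: det squared} with
$$A=\mathrm{Id}-\frac{xe^T\Delta}{|\phi(x)|},\qquad\Xi=g^2\Delta(\mathrm{Id}-ee^T)\Delta\preceq g^2\Delta^2.$$
The matrix $A^TA-\mathrm{Id}$ has rank at most two and norm at most $b^2-1$, where $b=1+|x|/|\phi(x)|$. By Cauchy--Schwarz the conditional mean of $|\det M(x)|$ is therefore at most
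\begin{equation}\label{eq: det upper}
b^2\Big(\int_0^\infty Ne^{Nf_x(s)}ds\Big)^{1/2},\qquad f_x(s)=\frac1N\sum_i\ln\big(1+sg^2\phi'(x_i)^2\big)-s.
\end{equation}
Since $-1\le f_x'(s)\le\frac1s-1$, the integral is at most $CN\max_te^{Nf_x(t)}$, where $t$ ranges over $\{0,\frac1N,\dots,1\}$.

Cover the given range of activities by $O(N\ln N)$ cells $D_q=[q(1-\frac1N),q]$ with $q$ in that range. For $q(x)\in D_q$ and $x=g\sqrt q\,y$ we have
$$\gamma_{g^2q(x)}(x)\,dx\le2\gamma_1(y)\,dy,\qquad b\le1+2g\|y\|,\qquad\Big|\sum_i(u(y_i)^2-1)\Big|\le1 .$$
Hence \eqref{eq: KR} gives, for any choice of numbers $\tau=\tau_{q,t}$,
\begin{equation}\label{eq: cell}
\E[\Num(D_q)]\le C\sqrt N\sum_te^{|\tau|/2}\,e^{N\Psi(q,t,\tau)}\int(1+2g\|y\|)^2\,\nu_{q,t,\tau}(y)\,dy,
\end{equation}
where $\nu_{q,t,\tau}$ is the probability density proportional to $\ell e^{-\tau u^2/2}\gamma_1$.

For fixed $\tau$, both $\Psi$ and the variance of $\nu_{q,t,\tau}$ are continuous in $(q,t)$. Let $I'>\sup_DI$. By compactness of $D\times[0,1]$, finitely many values of $\tau$ suffice to make $\Psi<I'$ at every point, and the integrals in \eqref{eq: cell} stay bounded. This proves a). For $\tau\ge0$ the continuity extends to $q=0$, with $u(y)=gy$, and $\Psi(0,t,t)=0$. The same argument on $[0,\qm]\times[0,1]$ gives the first claim in b).

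If $g<1$ then the integral in \eqref{eq: det upper} is at most $(1-g^2)^{-1}$. Since $|\phi(x)|\le|x|$, the condition $q(x)\in D_q$ forces $\|y\|^2\ge(1-\frac1N)g^{-2}$. The integral of $(1+2g\|y\|)^2\gamma_1(y)$ over this set is at most $Ce^{-cN}$. This completes b).

With high probability $\|G\|_\op\le3\sqrt N$ and, by \eqref{eq: SST}, $\smin(M(0))\ge N^{-2}$. Then every equilibrium $x\neq0$ has $|x|\ge cN^{-2}$ by \eqref{eq: isolation}, and $|\phi(x)|\ge|x|/(3g)$. So $q(x)\ge cN^{-5}$, which proves c).
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem: det}]
All estimates below hold with high probability, uniformly. Let $\Delta=\diag(u'(y_i))$ and $B=\Delta^{-1}-G^*/\sqrt N$, so that the Jacobian is $B\Delta$. We have $\|G^*\|_\op\le C\sqrt N$ and $\|B\|_\op\le2N^{K_0}$.

The vector $Be_1$ is deterministic, with coordinates $(u(y_i)/u'(y_i)-y_i)/|u(y)|$. Concavity and $\phi'''(0)<0$ give $u(s)>su'(s)$ for $s>0$. As some $|y_i|$ lies in $[1,2]$, we get $|Be_1|\ge c/\sqrt N$. Choose an orthonormal basis of the target space that starts with the direction of $Be_1$. Then $B$ is block triangular, with diagonal blocks $|Be_1|$ and a matrix $B'$ to which \eqref{eq: SST} applies. Thus $\smin(B')\ge N^{-2}$. Inverting the triangular matrix gives $\smin(B)\ge N^{-K_0-3}$, and so $\smin(B\Delta)\ge N^{-K}$.

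For the determinant we regularize the logarithm and use concentration, as in \cite{BBM22}. Replace $G^*e_1,G^*e_2$ by independent standard Gaussian vectors. This gives a standard Gaussian matrix $G_0$, and $B_0=\Delta^{-1}-G_0/\sqrt N$ differs from $B$ by rank at most two. Let $\eta=N^{-2/5}$ and $X=\sum_j\ln(s_j(B_0)^2+\eta^2)$. By the Hoffman--Wielandt inequality $X$ is an $\eta^{-1}$-Lipschitz function of $G_0$. Gaussian concentration gives $\ln\E e^X\le\E X+\eta^{-2}$ and $X\ge\E X-\eta^{-2}$. Keeping only $s\ge t$ in \eqref{eq: det squared},
$$\E e^X\ge\E[\det B_0^2]\ge e^{-Nt}\prod_i\big(u'(y_i)^{-2}+t\big).$$
Therefore
\begin{equation}\label{eq: X lower}
X+2\ln\det\Delta\ge2\sum_i\ln\ell(y_i)-Nt-2N^{4/5}.
\end{equation}

It remains to remove $\eta$. Let $k=\lceil\sqrt N\rceil$ and let $B_1$ consist of the first $N-k$ columns of $B_0$. By the negative second moment identity \cite[Lemma A.4]{TV10}, $\sum_js_j(B_1)^{-2}=\sum_jd_j^{-2}$, where $d_j$ is the distance of column $j$ from the span of the other columns of $B_1$. Given those columns, $Nd_j^2$ is a noncentral $\chi^2$ variable with $k+1$ degrees of freedom, so $\E d_j^{-2}\le N/(k-1)$. Since $s_j(B_0)\ge s_j(B_1)$, Markov's inequality gives
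$$\sum_{j\le N-k}\ln\big(1+\eta^2s_j(B_0)^{-2}\big)\le\eta^2N^{8/5}=N^{4/5}.$$
Now use $s_j(B)\ge s_{j+2}(B_0)$ for $j\le N-k-2$. The remaining $k+2$ singular values of $B$ are at least $N^{-K_0-3}$, and those of $B_0$ are at most $2N^{K_0}$. We obtain $2\ln|\det B|\ge X-2N^{4/5}$, and \eqref{eq: X lower} finishes the proof.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{lem: sec mom}]
Write $\E_y$ and $\E_{y,\tilde y}$ for integration over $\T$ and $\T^2$ against $\nu^{\otimes N}$ and $\nu^{\otimes2N}$. By \eqref{eq: KR},
\begin{equation}\label{eq: planted}
\E\sum_yw_y\psi(y,G)=\E_y\,\E\big[\psi(y,G)\one\{G\in\Good_y\}\ \big|\ Ge_y=z_y\big].
\end{equation}
So $\E L\to1$ by Lemma \ref{lem: det}.

For a pair $y,\tilde y$ let $Q$ be the Gram matrix of $u(y),u(\tilde y)$ with respect to $\langle\cdot,\cdot\rangle$, and let $\alpha=e_y^Te_{\tilde y}$ be the overlap. We have to estimate the means of $\sum w_yw_{\tilde y}$ and $\sum w_yw_{\tilde y}\alpha^2$. By \eqref{eq: weight} the pairs with $\tilde y=\pm y$ contribute $o(1)$.

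We claim that all other pairs of positive weight satisfy $\det Q\ge N^{-2K-6}$. Write $u(\tilde y)=au(y)+\zeta$ with $\zeta\perp u(y)$, so that $\det Q=Q_{11}|\zeta|^2/N$. Suppose that $|\zeta|\le N^{-K-2}$. Changing the sign of $\tilde y$ if necessary, we have $a=1+o(1)$. Both points are equilibria, so $|\tilde y-ay|\le\sqrt N|\zeta|$, and hence $|u(ay)-au(y)|\le C\sqrt N|\zeta|$. At a coordinate with $|y_i|\in[1,2]$, the derivative of $a\mapsto u(ay_i)-au(y_i)$ is bounded away from zero near $a=1$. So $|a-1|\le C\sqrt N|\zeta|$ and $|\tilde y-y|\le CN^{-K-1}$. This contradicts \eqref{eq: isolation} and proves the claim.

In the Kac--Rice formula for pairs the determinants cancel against the weights. The remaining pairs therefore contribute at most $\E_{y,\tilde y}[\mathcal R_\alpha\one\{\det Q\ge N^{-2K-6}\}]$ to $\E L^2$, where
\begin{equation}\label{eq: Mehler}
\mathcal R_\alpha=\frac{\gamma_Q(y,\tilde y)}{\gamma_{Q_{11}}(y)\gamma_{Q_{22}}(\tilde y)}=\mathcal K_\alpha(z_y,z_{\tilde y}),\qquad
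\mathcal K_\alpha(z,\tilde z)=\frac{\exp\Big(\frac{2\alpha z^T\tilde z-\alpha^2(|z|^2+|\tilde z|^2)}{2(1-\alpha^2)}\Big)}{(1-\alpha^2)^{N/2}}.
\end{equation}
Here $\mathcal K_\alpha$ is the Mehler kernel. The same bound with an extra factor $\alpha^2$ holds for the second sum.

\emph{Large overlaps.} Fix $\alpha_0>0$ and let $|\alpha|\ge2\alpha_0$. The quadratic forms in \eqref{eq: fQ}, summed over the coordinates, add up to $2N$. So \eqref{eq: weight} gives
$$\nu(y)\nu(\tilde y)\mathcal R_\alpha=e^{o(N)}\prod_if_Q(y_i,\tilde y_i).$$
Since $\|Q^{-1}\|_\op$ is polynomially bounded, rounding $Q$ to a grid of mesh $N^{-C}$, with $C$ large, changes the product by a bounded factor. There are polynomially many grid points $Q'$. Each contributes at most $e^{o(N)}F(Q')^N$, which is exponentially small by \eqref{eq: two point cond}.

\emph{Small overlaps.} Let $A=\sqrt N\langle u(y),u(\tilde y)\rangle$ and $B=\sqrt N\langle y,\tilde y\rangle$. Under $\nu^{\otimes2N}$ this is a normalized sum of independent centered vectors with exponential moments. We have $\Var A=1$, $\Var B=v^2$ and covariance $m^2$. On $\T^2$ and for $|\alpha|\le\frac12$, $\lambda\in[0,1]$,
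\begin{equation}\label{eq: local}
\ln\mathcal K_{\lambda\alpha}(z_y,z_{\tilde y})=\lambda AB+\lambda^2\big(\tfrac12-v\big)A^2+O\big((\alpha^2+N^{-1/3})(A^2+B^2)\big).
\end{equation}
For the Gaussian limit $(A_\infty,B_\infty)$, integrating first over $B_\infty$ gives
\begin{equation}\label{eq: Gamma}
\E\exp\big(\lambda A_\infty B_\infty+\lambda^2(\tfrac12-v)A_\infty^2\big)=\Gamma(\lambda).
\end{equation}

Let $X$ be the norm of $(A,B)$ defined by the inverse covariance matrix. Since $\Gamma(1)<\infty$, there is $\eta\in(0,\frac14)$ with $AB+(\frac12-v)A^2\le(\frac12-2\eta)X^2$. Chernoff's bound in finitely many directions gives $\rho_0>0$ such that
$$\P(X\ge x)\le Ce^{-(1-\eta)x^2/2}\qquad\text{for }0\le x\le\rho_0\sqrt N.$$
Now take $\alpha_0$ small and let $|\alpha|\le2\alpha_0$. Then $\mathcal R_\alpha\le e^{CN\alpha_0}$, so the event $X>\rho_0\sqrt N$ contributes $o(1)$. On its complement $\mathcal R_\alpha\le e^{(1/2-\eta)X^2}$ by \eqref{eq: local}, and this truncated variable is uniformly integrable. By the central limit theorem the small overlaps contribute $\Gamma(1)+o(1)$. With the extra factor $\alpha^2$ they contribute $o(1)$.
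\end{proof}

\section{Maximization of the two point function}\label{sec: two point}
In this section we verify \eqref{eq: two point cond}.

\begin{theorem}[The two point function is largest at overlap zero]\label{thm: two point}
For every $g_1>1$ there is $\eta>0$ such that \eqref{eq: two point cond} holds whenever $1<g\le g_1$ and
$$q\le\eta,\qquad0<\tau\le1,\qquad(t-\tau)^2\le\eta\tau.$$
\end{theorem}

We first change variables. For now let $\tau\in[-\frac1{2g^2},1]$ be arbitrary, and put
$$r(y)=y\sqrt{1+\tau\,u(y)^2/y^2},\qquad h=\frac{u'^2}{1+\tau u'^2},\qquad\chi=\frac{u-yu'}{y+\tau uu'}.$$
We have $rr'=y+\tau uu'$, and both $u/y$ and $u'$ lie in $(0,g]$. So $r$ is an odd increasing bijection of $\R$, with $r/y$ and $r'$ bounded above and below. We regard all functions of $y$ as functions of $r$. The identity $(1+\tau u'^2)r^2-(y+\tau uu')^2=\tau(u-yu')^2$ gives
\begin{equation}\label{eq: W}
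W:=\frac\ell{r'}=\sqrt{1+(t-\tau)h}\,\sqrt{1+\tau\chi^2},\qquad\Psi(q,t,\tau)=\ln\E[W(Z)]+\frac{\tau-t}2 ,
\end{equation}
where $W(Z)$ is the value at $r=Z$. The function $W$ is even and bounded above and below. At $\tau=\tau(q,t)$, the law of $r$ under $\nu$ has density $J\gamma_1$ with $J=W/\E[W(Z)]$.

For $\tau>0$ the variable $r$ is the signed radius along a plane curve:
\begin{equation}\label{eq: polar}
\big(y,\sqrt\tau\,u(y)\big)=r\,(\cos\theta,\sin\theta),\qquad r\frac{d\theta}{dr}=-\sqrt\tau\,\chi .
\end{equation}
The angle $\theta\in(0,\frac\pi2)$ is even in $r$.

\begin{rem}
For $t=\tau>0$, formula \eqref{eq: W} says that $e^\Psi$ is the length of this curve with respect to the weight $\gamma_1(r)$. A straight line through the origin has length $1$, and a bent curve is longer. This is why the complexity is positive. The next lemma shows that the same bending makes correlated pairs of equilibria rare.
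\end{rem}

\begin{lemma}\label{lem: polar}
There is an absolute constant $c_0>0$ with the following property. Let $\tau>0$ and $\kappa\in(0,1]$. If $J\ge\frac12$ and $|d\theta/dr|\ge\kappa$ on $[\frac12,5]$, and $\Var J(Z)<c_0\kappa^2$, then \eqref{eq: two point cond} holds.
\end{lemma}

\begin{proof}
Let $Q_{11},Q_{22}\in[0.99,1.01]$. By symmetry we may assume $Q_{12}>0$. Let $(R,\tilde R)$ have density $\gamma_Q$ and correlation $\alpha$. Write $\tilde R=aR+sZ$ with $Z$ independent of $R$, where $a=Q_{12}/Q_{11}$ and $s^2=\det Q/Q_{11}$. The off-diagonal entry of $Q^{-1}$ is $-a/s^2$. Put $A=aR\tilde R/s^2$ and $\omega=\theta(R)-\theta(\tilde R)$. By \eqref{eq: polar} we have $y\tilde y+\tau u(y)u(\tilde y)=r\tilde r\cos(\theta-\tilde\theta)$, and so
$$F(Q)=\E\Big[J(R)J(\tilde R)\,e^{-A(1-\cos\omega)}\Big]=\E\Big[J(R)J(\tilde R)\frac{\cosh(A\cos\omega)}{\cosh A}\Big].$$
In the second step we averaged over the signs of $R$ and $\tilde R$, using that $J$ and $\theta$ are even. Since $x\mapsto\ln\cosh\sqrt x$ is concave,
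$$\frac{\cosh(A\cos\omega)}{\cosh A}\le\exp\Big(-\frac12A\tanh(A)\sin^2\omega\Big)\le1 .$$

Consider the event that $R\in[1,2]$, $Z\in[1,2]$ and $|\tilde R-R|\ge s/4$. Given $R$, the last condition excludes only an interval of length $\frac12$ for $Z$. So the event has probability at least an absolute constant. On it we have $\frac12\le a+s\le\tilde R\le5$. Therefore
$$J(R)J(\tilde R)\ge\frac14,\qquad\frac{\kappa s}4\le|\omega|\le\frac\pi2,\qquad A\ge\frac a{2s^2}\ge\frac a3 .$$
The powers of $s$ cancel, and $A\tanh(A)\sin^2\omega\ge c\kappa^2\alpha^2$ with $c$ absolute. It follows that
$$F(Q)\le\E[J(R)J(\tilde R)]-c_0\kappa^2\alpha^2 .$$

As $J$ is even, its Hermite expansion has no linear term. Hence
$$\E[J(R)J(\tilde R)]\le\E[J(R)]\,\E[J(\tilde R)]+\alpha^2\sqrt{\Var J(R)\Var J(\tilde R)}.$$
Since $J$ is bounded and continuous with $\E J(Z)=1$, we conclude that
$$F(Q)\le1-\alpha^2\big(c_0\kappa^2-\Var J(Z)\big)+o(1)$$
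as $Q_{11},Q_{22}\to1$, uniformly in $\alpha$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm: two point}]
The constants here depend only on $\phi$ and $g_1$. For all $y\in\R$ we have $u=gy-\frac13g^3qy^3+O(q^2|y|^5)$. Likewise, for $\tau\in[-\frac1{2g^2},1]$,
\begin{equation}\label{eq: Taylor}
u'=g-g^3qy^2+O(q^2y^4),\qquad\chi=\frac{2g^3qy^2}{3(1+\tau g^2)}+O(q^2y^4).
\end{equation}
Stopping the expansions one step earlier gives $|\chi|+|h-h(0)|\le Cqr^2$. By \eqref{eq: W} and the hypotheses,
$$|J(r)-1|\le C\big(|t-\tau|q+\tau q^2\big)(1+r^4)\le C\sqrt{\eta\tau}\,q\,(1+r^4).$$
So $\Var J(Z)\le C\eta\tau q^2$, and $J\ge\frac12$ on $[\frac12,5]$ if $\eta$ is small. For small $\eta$, \eqref{eq: polar} and \eqref{eq: Taylor} also give $|d\theta/dr|\ge c\sqrt\tau\,q$ on $[\frac12,5]$. Thus Lemma \ref{lem: polar} applies with $\kappa=c\sqrt\tau\,q$ once $\eta$ is small enough.
\end{proof}

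\section{From matching moments to high probability}\label{sec: whp}
Since $\Gamma(1)>1$, Lemma \ref{lem: sec mom} alone bounds $L$ from below only with positive probability. In this section we close that gap.

\begin{theorem}[Quenched lower bound]\label{thm: lower}
If $(q,t)$ is admissible then for all $\delta>0$, with high probability,
$$\Num([q-\delta,q+\delta])\ge e^{N(I(q,t)-3\delta)}.$$
\end{theorem}

\begin{proof}
We may assume $\delta<I(q,t)/2$. Points of $\T$ have activity $q+o(1)$. By \eqref{eq: weight} it therefore suffices to show that
\begin{equation}\label{eq: tight}
\lim_{a\searrow0}\limsup_{N\to\infty}\P(L<a)=0 .
\end{equation}

Fix $\rho\in(0,1)$ and let $G'$ be an independent copy of $G$. Let $T$ be the Ornstein--Uhlenbeck operator $T\psi(G)=\E'\psi(\rho G+\sqrt{1-\rho^2}G')$, and put $U=TL$. The operator $T$ is self-adjoint and acts separately on the independent parts $Ge_y$ and $G(\mathrm{Id}-e_ye_y^T)$ of $G$. Applying \eqref{eq: planted} to test functions $T\psi$ gives
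\begin{equation}\label{eq: U}
U=\E_y[\Lambda_y\pi_y],\qquad S:=T\sum_yw_ye_ye_y^T=\E_y[\Lambda_y\pi_y\,e_ye_y^T],
\end{equation}
where $\Lambda_y(G)=\mathcal K_\rho(Ge_y,z_y)$ and
$$\pi_y(G)=\P'\Big(z_ye_y^T+\big(\rho G+\sqrt{1-\rho^2}G'\big)(\mathrm{Id}-e_ye_y^T)\in\Good_y\Big).$$
For fixed $y$ the variables $\Lambda_y$ and $\pi_y$ are independent, $\E\Lambda_y=1$, and $\E\pi_y\to1$ uniformly by Lemma \ref{lem: det}. So $\bar U:=\E_y[\Lambda_y]$ satisfies $\E|\bar U-U|\to0$.

\emph{Step 1: $L$ is stable under noise.} Mehler's formula gives $\E[\Lambda_y\Lambda_{\tilde y}]=\mathcal K_{\rho^2\alpha}(z_y,z_{\tilde y})$. Tilt the law of $G$ by $\Lambda_y\Lambda_{\tilde y}$, and take an orthonormal basis with $e_1=e_y$ and $e_{\tilde y}\in\operatorname{span}(e_1,e_2)$. The tilt leaves $Ge_3,\dots,Ge_N$ unchanged. The pairs $((Ge_1)_i,(Ge_2)_i)$ become independent Gaussian vectors with a common covariance, which is at most the identity. Their means are bounded by $C_\rho(|(z_y)_i|+|(z_{\tilde y})_i|)$. So under the tilted law the matrix in the definition of $\pi_y$ satisfies the hypotheses of Lemma \ref{lem: det}. The same holds for $\pi_{\tilde y}$. Hence
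$$\E[U^2]=(1-o(1))\,\E_{y,\tilde y}\big[\mathcal K_{\rho^2\alpha}(z_y,z_{\tilde y})\big]\ge\Gamma(\rho^2)-o(1),$$
by \eqref{eq: local}, \eqref{eq: Gamma} and Fatou's lemma. Together with Lemma \ref{lem: sec mom} this gives $\E L^2-\E U^2\le C_1(1-\rho^2)+o(1)$, where $C_1=\max_{[0,1]}|\Gamma'|$.

On the $n$-th Wiener chaos $T$ acts as $\rho^n$. We have $(1-\rho^n)^2\le1-\rho^{2n}$ and $n\rho^{2n}(1-\rho^2)\le1-\rho^{2n}$. Therefore
\begin{equation}\label{eq: stability}
\E[(L-U)^2]\le C_1(1-\rho^2)+o(1),\qquad\E|\nabla U|^2\le C_1+o(1).
\end{equation}
The point is that $C_1$ does not depend on $\rho$.

\emph{Step 2: A good set of positive probability.} Let
$$V=\E_y[\pi_y\nabla\Lambda_y]=\nabla U-\E_y[\Lambda_y\nabla\pi_y].$$
Gaussian integration by parts in $G'$ and Cauchy--Schwarz give $|\nabla\pi_y|^2\le(1-\pi_y)/(1-\rho^2)$. So $\E|V-\nabla U|\to0$. Also $\E|S|^2\to0$ by Lemma \ref{lem: sec mom}, since $T$ is a contraction on $L^2$. By the Paley--Zygmund and Markov inequalities there are $c_2,C_2>0$, independent of $\rho$, such that
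$$\mathcal A=\big\{G:\ U\ge\tfrac12,\ |V|\le C_2,\ |S|\le1-\rho^2\big\}$$
has probability at least $c_2$ for large $N$.

\emph{Step 3: Convexity.} Let $G\in\mathcal A$ and let $H$ be a matrix with $|H|\le k$. By \eqref{eq: Mehler},
$$\ln\Lambda_y(G+H)=\ln\Lambda_y(G)+\nabla\ln\Lambda_y(G)\cdot H-\frac{\rho^2|He_y|^2}{2(1-\rho^2)}.$$
Apply Jensen's inequality to the probability measure on $\T$ with weights $\Lambda_y(G)\pi_y(G)/U(G)$. With $U,V,S$ evaluated at $G$ it gives
$$\bar U(G+H)\ge\E_y[\Lambda_y(G+H)\pi_y(G)]\ge U\exp\Big(-\frac{k|V|}U-\frac{k^2|S|}{2(1-\rho^2)U}\Big)\ge\frac12e^{-2C_2k-k^2}=:2a .$$

Let $\eps>0$. By Gaussian concentration there is $k$, depending only on $c_2$ and $\eps$, such that the $k$-neighborhood of $\mathcal A$ has probability at least $1-\eps$. So $\P(\bar U<2a)\le\eps$ for large $N$, with $a$ independent of $\rho$. By \eqref{eq: stability},
$$\limsup_{N\to\infty}\P(L<a)\le\eps+a^{-1}\sqrt{C_1(1-\rho^2)}.$$
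Letting $\rho\nearrow1$ proves \eqref{eq: tight}.
\end{proof}

\section{Proof of the main results}\label{sec: main}
It remains to check that the relevant parameters are admissible.

\begin{proof}[\bf Proof of Theorem \ref{thm: quenched} a)]
As an infimum of continuous functions $I(q,t)$ is upper semicontinuous, and hence so is $I(q)$. The upper bound thus follows from Lemma \ref{lem: first mom} a) and Markov's inequality.

As $q\searrow0$ we have, uniformly in $(t,\tau)\in[0,1]^2$,
\begin{equation}\label{eq: linear limit}
\Psi(q,t,\tau)\to f(t)-f(\tau),\qquad f(t)=\tfrac12\big(\ln(1+tg^2)-t\big).
\end{equation}
The function $f$ is strictly concave with maximum at $t_*=1-g^{-2}\in(0,1)$. Since $\Psi$ is convex in $\tau$, it follows that $\tau(q,t)\to t_*$ and $I(q,t)\to f(t)-f(t_*)$, uniformly in $t$. So any maximizer $t(q)$ of $I(q,\cdot)$ also tends to $t_*$. For small $q$ the pair $(q,t(q))$ therefore satisfies the hypotheses of Theorem \ref{thm: two point}.

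For small $q$ the continuous map $\tau(q,\cdot)$ sends $[0,1]$ into $(0,1)$, so it has a fixed point $t=\tau>0$. There \eqref{eq: W} gives
$$I(q)\ge I(q,t)=\ln\E\sqrt{1+\tau\chi(Z)^2}>0 .$$
Thus $(q,t(q))$ is admissible, and Theorem \ref{thm: lower} gives the lower bound.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm: quenched} b)]
We first localize $q$ and $t$. Letting $\tau\to-\infty$ shows that $I(\qm)=-\infty$, so let $q<\qm$. There is $c_1>0$ with $\phi'^2\le1-c_1\phi^2$. Indeed $1-\phi'(x)^2\sim2x^2$ at the origin, $\phi'$ is nonincreasing in $|x|$, and $\phi$ is bounded. By \eqref{eq: nu}, Jensen's inequality and $\int u^2\nu=1$, for any $g$,
\begin{equation}\label{eq: crude}
I(q,t)=\int\nu\ln\ell-\frac t2-\int\nu\ln\frac\nu{\gamma_1}\le\frac12\Big(\ln\big(1+tg^2(1-c_1q)\big)-t\Big).
\end{equation}
Let $g=1+\eps$ with $\eps>0$ small. By \eqref{eq: crude}, $I(q,t)>0$ forces $q,t\le C_3\eps$ for a constant $C_3$. We assume these bounds from now on.

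Let $|\tau|\le(2C_3+3)\eps$, and put $d=t-\tau$ and $a=2\eps-2q-t$. We have $y=r(1+O(\eps))$, so \eqref{eq: Taylor} gives
$$h=1+2\eps-\tau-2qr^2+O(\eps^2(1+r^4)),\qquad\chi=\tfrac23qr^2+O(\eps^2(1+r^4)).$$
Both $h$ and $\chi$ are bounded. By \eqref{eq: W},
$$\ln W-\frac d2=\frac d2(2\eps-\tau-2qr^2)-\frac{d^2}4+\frac29\tau q^2r^4+O\big((|d|\eps^2+\eps^4)(1+r^8)\big).$$
The left hand side is bounded and is $O(\eps^2(1+r^8))$. So $\Psi$ differs from its Gaussian mean by $O(\eps^4)$. Using $\E Z^4=3$ and $\tau=t-d$ we get
\begin{equation}\label{eq: expansion}
\Psi(q,t,\tau)=\frac23tq^2+\frac{(d+a)^2-a^2}4+O(|d|\eps^2+\eps^4).
\end{equation}
Here $d+a=2\eps-2q-\tau$, and the first and last terms are $O(\eps^3)$. By convexity in $\tau$, the minimizer $\tau(q,t)$ lies in the range considered and satisfies $d+a=O(\eps^{3/2})$.

Choosing $d=-a$ in \eqref{eq: expansion}, and then using $t=2\eps-2q-a$, we find
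\begin{equation}\label{eq: I upper}
I(q,t)\le\frac23tq^2-\frac{a^2}8+O(\eps^4)\le\frac43(\eps-q)q^2+O(\eps^4)\le\frac{16}{81}\eps^3+O(\eps^4).
\end{equation}
At $q=t=\frac23\eps$ we have $a=0$. There \eqref{eq: expansion} gives $I(q,t)\ge\frac{16}{81}\eps^3-O(\eps^4)$, because $d^2/4-C|d|\eps^2\ge-C^2\eps^4$. This proves \eqref{eq: cubic}.

Now let $(q,t)$ be any pair with $I(q,t)\ge\eps^3/10$. The first inequality in \eqref{eq: I upper} forces $t\ge c\eps$ and $a=O(\eps^{3/2})$. So the minimizer satisfies $t-\tau=O(\eps^{3/2})$ and $\tau\ge c\eps/2$. For small $\eps$, Theorem \ref{thm: two point} with $g_1=2$ shows that all these pairs are admissible. The supremum of $I$ over them is $\Sigma(g)$, so Theorem \ref{thm: lower} gives the lower bound on $\Num$. The upper bound follows from Lemma \ref{lem: first mom} b), c) and Markov's inequality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm: transition}]
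The origin is always an equilibrium. For $g<1$ the claim follows from Lemma \ref{lem: first mom} b) and c). For $g=1$ it follows in the same way, since $\Sigma(1)\le0$ by \eqref{eq: crude}. For $g>1$ it follows from Theorem \ref{thm: quenched} a).
\end{proof}

\end{document}
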